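\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\atw}{\alpha\text{-}\mathsf{tw}}
\newcommand{\PP}{\mathcal{P}}

\title{The Structure of $K_{1,d}$-Free Graphs\\ Excluding a String Graph as an Induced Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A string graph is an intersection graph of curves in the plane. Planar graphs, complete graphs and complete bipartite graphs are examples.
We prove that for every string graph $H$ and every $d$ there is a $t$ such that every $K_{1,d}$-free graph excluding $H$ as an induced minor becomes $K_t$-\emph{minor}-free after contracting a set of disjoint stars.
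The Graph Minor Structure Theorem therefore applies to these graphs, with vertices replaced by sets of independence number less than $d$.
The statement fails for every $H$ that is not a string graph.

The main step is an induced grid theorem for the Hadwiger number: a graph of bounded degree with a sufficiently large clique minor contains any prescribed string graph as an induced minor.
For planar $H$ the contracted graph has bounded treewidth, which yields the conjecture of Dallard et al.\ on the tree-independence number of $K_{1,d}$-free graphs.
\end{abstract}

\section{Introduction}

The graph minor theory of Robertson and Seymour rests on two structural results.
The Grid Theorem \cite{GM5} says that excluding a planar minor bounds the treewidth.
The Graph Minor Structure Theorem \cite{GM16} deals with a non-planar excluded minor: the graph is then built by clique-sums from pieces that almost embed in surfaces of bounded genus.

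Much recent work asks how far this theory extends to \emph{induced minors}, where one may delete vertices and contract edges but may not delete edges.
For graphs of bounded degree, Korhonen showed that the first of the two results carries over.

\begin{theorem}[\cite{Kor}]\label{thm:korhonen}
For all $k$ and $\Delta$ there is a $w$ such that every graph of maximum degree at most $\Delta$ and treewidth at least $w$ contains the $(k\times k)$-grid as an induced minor.
\end{theorem}

To include dense graphs, one considers \emph{$K_{1,d}$-free} graphs, in which the star $K_{1,d}$ is forbidden only as an induced subgraph.
The role of treewidth is then played by the \emph{tree-independence number} $\atw(G)$ \cite{Yolov,DMS}, the least $a$ such that $G$ has a tree-decomposition whose bags have independence number at most $a$.
Dallard, Krnc, Kwon, Milani\v{c}, Munaro, \v{S}torgel, and Wiederrecht proposed the following.

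\begin{conjecture}[\cite{DKKMMSW}]\label{conj:grid}
For all $k$ and $d$, the $K_{1,d}$-free graphs that exclude the $(k\times k)$-grid as an induced minor have bounded tree-independence number.
\end{conjecture}

The conclusion has been proved when the excluded graph is a wheel \cite{CHMW}, a ladder \cite{CW} or an apex-forest \cite{HJ}, and there is a result for outerstring graphs \cite{BCKV}.
For grids, a bound polylogarithmic in the number of vertices is given in \cite{CCPR}.

Less is known when the excluded induced minor is not planar.
Such graphs have small separators in terms of their number of edges \cite{KL} and bounded Assouad--Nagata dimension \cite{HIMW}, but we know of no counterpart of the Structure Theorem, even for bounded degree.
One would like to obtain it by a reduction to graphs excluding a minor.
A reduction through region intersection graphs was refuted by Bonnet and Hickingbotham \cite{BH}.
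Another, in the spirit of Georgakopoulos and Papasoglu \cite{GP}, asks for a quasi-isometry to a graph excluding a minor. It is known when the host graph is a string graph \cite{Davies,CCTZ}.

\subsection{Our results}

We give such a reduction for $K_{1,d}$-free graphs, and we determine exactly the excluded graphs for which it holds.

A \emph{star partition} of $G$ is a partition $\PP$ of $V(G)$ in which every part has a vertex, its \emph{centre}, adjacent to all other vertices of the part.
If $G$ is $K_{1,d}$-free with $d\ge2$, every part has independence number less than $d$.
The \emph{quotient} $G/\PP$ has the parts as vertices, two parts being adjacent when an edge of $G$ joins them.

\begin{theorem}\label{thm:main}
For every string graph $H$ and every $d\ge 2$ there is a $t$ such that for every $K_{1,d}$-free graph $G$, either
\begin{enumerate}
\item $G$ contains $H$ as an induced minor, or
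\item $G$ has a star partition $\PP$ such that $G/\PP$ has no $K_t$ minor.
\end{enumerate}
\end{theorem}

The partition is found by a polynomial-time greedy procedure that does not depend on $H$ or $d$.
Two vertices whose parts are at distance $r$ in $G/\PP$ are at distance between $r$ and $3r+2$ in $G$, so the theorem provides the quasi-isometry mentioned above.
It applies to every planar graph $H$, and also to $K_s$ and $K_{s,s}$ for all $s$.
It cannot be extended to any further $H$, even with much larger parts.

\begin{theorem}\label{thm:tight}
If $H$ is not a string graph, then for every $t$ there is a $K_{1,5}$-free graph $G$ excluding $H$ as an induced minor such that $G/\PP$ has a $K_t$ minor for every partition $\PP$ of $V(G)$ into connected sets of independence number at most $t$.
\end{theorem}

Most of the work goes into the case of bounded degree, where no contraction is needed.
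The following theorem does for the \emph{Hadwiger number}, the order of a largest clique minor, what Theorem~\ref{thm:korhonen} does for treewidth.

\begin{theorem}\label{thm:degree}
For every string graph $H$ and every $\Delta$ there is an $N$ such that every graph of maximum degree at most $\Delta$ with a $K_N$ minor contains $H$ as an induced minor.
\end{theorem}

In Section~\ref{sec:crossed} we describe one sequence of graphs of maximum degree at most $6$, the \emph{crossed grids}, whose induced minors are exactly the string graphs.
Thus a class of bounded degree excludes a minor if and only if it excludes a crossed grid as an induced minor.

We also deduce Conjecture~\ref{conj:grid}, and with it the double ladder and double wheel conjectures of Choi and Wiederrecht \cite{CW}.
Further consequences are the bound $\atw(G)\in\mathcal O(\sqrt{\alpha(G)})$ for $K_{1,d}$-free graphs excluding a fixed string graph, and a characterization of the hereditary $K_{1,d}$-free classes in which the clique number bounds the Hadwiger number.

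\subsection{The problem of keeping a crossing}

Korhonen's proof contracts small disjoint sets, finds a sparse subgraph, and undoes the contraction.
This works because such contractions change the treewidth by at most a constant factor.
The Hadwiger number has no such stability: contracting a single matching makes a crossed grid planar.

We therefore use the clique minor in another way.
One half of it gives an induced grid, and the other half is linked to one side of that grid.
The second half then supplies two disjoint objects: a family of paths that leave this side and return to it, and a connected set $Z$ that touches the side between any two of the paths.
We make the paths pairwise non-adjacent without using $Z$.
They fold the grid so that its former side runs through the middle of a new induced grid.
Now $Z$ meets the new grid in many interior places, and bounded degree lets us cut $Z$ into pieces that each provide one crossing.

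\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and states the results we quote.
Section~\ref{sec:crossed} introduces crossed grids and two intermediate structures.
In Section~\ref{sec:clean} we clean the first of these into a crossed grid, and in Section~\ref{sec:spine} we find the second in a graph with a large clique minor.
Section~\ref{sec:jumps} connects the two and proves Theorem~\ref{thm:degree}.
Section~\ref{sec:star} constructs the star partition and proves Theorem~\ref{thm:main}.
Section~\ref{sec:cons} contains the consequences and the proof of Theorem~\ref{thm:tight}, and Section~\ref{sec:conc} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and all parameters are positive integers.
We write $[a,b]$ for the set of integers from $a$ to $b$, and $[b]$ for $[1,b]$.
A vertex set is \emph{connected} if it induces a connected graph.
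Two disjoint vertex sets are \emph{adjacent} if an edge joins them, and \emph{anticomplete} otherwise.
We identify a path with its vertex set when convenient.
An \emph{$A$--$B$ path} has one end in $A$, the other in $B$, and no internal vertex in $A\cup B$.
A \emph{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its \emph{order} is $|A\cap B|$.

A \emph{model} of $F$ in $G$ is a family $W=(W_v)_{v\in V(F)}$ of disjoint connected sets, the \emph{branch sets}, such that $W_u$ and $W_v$ are adjacent whenever $uv\in E(F)$.
It is \emph{induced} if all other pairs of branch sets are anticomplete.
Thus $F$ is a minor of $G$ exactly when it has a model, and an induced minor exactly when it has an induced model.
For a vertex set or subgraph $U$ of $F$, let $W_U$ be the union of its branch sets.
If $Y\subseteq V(G)$ is disjoint from $W_F$, the \emph{trace} of $Y$ is the set of $v\in V(F)$ such that $W_v$ is adjacent to $Y$.

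For integer intervals $I$ and $J$, the \emph{grid} on $I\times J$ joins $(x,y)$ to $(x',y')$ when $|x-x'|+|y-y'|=1$.
The vertex $(x,y)$ lies in \emph{column} $x$ and \emph{row} $y$.
A \emph{subgrid} is given by subintervals of $I$ and $J$, and a \emph{strip} is a subgrid of the form $I'\times J$.
A vertex is \emph{$L$-deep} in a subgrid if it lies in that subgrid but not in its first or last $L$ rows or columns.
Between grid vertices, \emph{distance} always means $\max\{|x-x'|,|y-y'|\}$.

We use two standard facts about string graphs.
They are the intersection graphs of connected subgraphs of planar graphs, and so are closed under induced minors.
They also have representations by simple polygonal curves with finitely many intersection points, each a proper crossing of exactly two curves.

\begin{observation}\label{obs:digraph}
A digraph with $(2D+1)q$ vertices and maximum out-degree at most $D$ has $q$ vertices with no arc between them.
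\end{observation}

Indeed, its underlying graph is $2D$-degenerate and hence $(2D+1)$-colourable.

\subsection{Disjoint paths}

Besides Theorem~\ref{thm:korhonen}, the proof of Theorem~\ref{thm:degree} uses three published results.
The first is the induced Menger theorem for bounded degree.

\begin{theorem}[\cite{GKL,HNST}]\label{thm:menger}
For all $q$ and $\Delta$ there is a $p\ge q$ such that a graph of maximum degree at most $\Delta$ with $p$ disjoint $A$--$B$ paths has $q$ pairwise anticomplete $A$--$B$ paths.
\end{theorem}

The second is the Unique Linkage Theorem of Robertson and Seymour, in its irrelevant-vertex form.

\begin{theorem}[\cite{GM21,GM22,KW}]\label{thm:linkage}
For every $p$ there is a $w(p)$ with the following property.
If $\tw(G)\ge w(p)$, then for every family of at most $p$ disjoint paths in $G$ there is a family of disjoint paths with the same pairs of ends that misses some vertex of $G$.
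\end{theorem}

The third is a special case of a theorem of Marx, Seymour, and Wollan.

\begin{theorem}[{\cite[2.1]{MSW}}]\label{thm:rooted}
Let $n\ge2$ and $g>3n^2$. Let $W$ be a model of the $(g\times g)$-grid in $G$, and let $Z$ be a set of $n$ vertices.
Suppose that no separation $(A,B)$ of order less than $n$ has $Z\subseteq A$ and $W_R\subseteq B$ for some row $R$.
Then there are an $(n\times n)$-subgrid $\Gamma$ with $W_\Gamma\cap Z=\emptyset$, a side $v_1,\dots,v_n$ of $\Gamma$, and disjoint paths $P_1,\dots,P_n$ such that $P_i$ starts in $Z$, ends in $W_{v_i}$, and has no other vertex in $W_\Gamma$.
\end{theorem}

\section{Crossed grids and related structures}\label{sec:crossed}

The \emph{crossed grid} $X_n$ is the grid on $[n]\times[2n]$ together with both diagonals of every face between rows $n$ and $n+1$; see Figure~\ref{fig:crossed}.
Such graphs are a familiar source of clique minors in proofs of the Flat Wall Theorem \cite{KTW}.

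\begin{figure}[ht]
\centering
\begin{tikzpicture}[x=0.9cm,y=0.45cm]
\foreach \x in {1,...,4} \draw (\x,1)--(\x,8);
\foreach \y in {1,...,8} \draw (1,\y)--(4,\y);
\foreach \x in {1,2,3} {\draw (\x,4)--(\x+1,5); \draw (\x,5)--(\x+1,4);}
\foreach \x in {1,...,4} \foreach \y in {1,...,8} \fill (\x,\y) circle (1.6pt);
\end{tikzpicture}
\caption{The crossed grid $X_4$.}\label{fig:crossed}
\end{figure}

\begin{lemma}\label{lem:string}
A graph is a string graph if and only if it is an induced minor of $X_n$ for some $n\ge2$.
\end{lemma}

\begin{proof}
Draw $X_n$ with straight lines, and represent each vertex by the union of the closed half-edges at it.
The corners of a crossed face are pairwise adjacent, so two of these sets meet exactly when their vertices are adjacent.
Hence $X_n$ and all its induced minors are string graphs.

Conversely, represent $H$ by polygonal curves as in Section~\ref{sec:prelim}.
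Draw a simple polygonal line through all crossings and all ends of curves, so that it meets the curves in finitely many points and crosses every curve it meets, except at that curve's ends.
After a homeomorphism, this line is the horizontal axis.
It cuts the curves into arcs, each lying in the upper or the lower half-plane.

Go through the points of the curves on the axis from left to right.
Give each crossing two consecutive columns and each other point one column, and leave an unused column between successive points.
Let $n$ be the number of columns needed.
In each half-plane two arcs end at each crossing. We give the left column to the left arc and the right column to the right arc.
Every arc now has two columns $i<j$ with $j-i\ge2$.
The column intervals of two arcs in the same half-plane are disjoint or strictly nested.

Replace an upper arc with columns $i<j$ by the path that goes from $(i,n+1)$ up to row $n+j-i$, along this row, and down to $(j,n+1)$.
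Treat lower arcs symmetrically, starting from row $n$.
The heights of nested paths differ by at least $2$.
So the paths are disjoint, and two of them are adjacent in $X_n$ exactly when their arcs share an end.
Taking the union of the paths of each curve gives an induced model of $H$.
\end{proof}

We reach the crossed grid through two looser structures.

\begin{definition}
A \emph{$(q,D,L)$-jump system} consists of an induced model $W$ of a grid $\Gamma$, disjoint strips $\Gamma_1,\dots,\Gamma_q$ of $\Gamma$, and pairwise anticomplete connected sets $Y_1,\dots,Y_q$ disjoint from $W_\Gamma$, such that for each $i$ the trace of $Y_i$
\begin{itemize}
\item has at most $D$ vertices, and
\item contains two vertices $u_i,v_i$ at distance at least $2$ that are both $L$-deep in $\Gamma_i$.
\end{itemize}
\end{definition}

\begin{definition}
A \emph{$k$-grid with a spine} consists of an induced model of the grid on $[-k,k]^2$ and a connected set $Z$, disjoint from the model, whose trace contains row $0$.
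\end{definition}

The \emph{spine} $Z$ may have any number of other neighbours in the model.

\section{Cleaning a jump system}\label{sec:clean}

\begin{lemma}\label{lem:clean}
Let $n\ge2$, $q=(2D+1)n$ and $L=2n(D+1)$.
Every graph with a $(q,D,L)$-jump system contains $X_n$ as an induced minor.
\end{lemma}

\begin{proof}
Draw an arc from $i$ to $j\neq i$ if the trace of $Y_i$ meets $\Gamma_j$.
By Observation~\ref{obs:digraph} we can keep $n-1$ indices with no arc between them. Number them $1,\dots,n-1$ from left to right.
Contract each branch set to a vertex, contract each kept $Y_i$ to a vertex $y_i$, and delete everything else.
What remains is $\Gamma$ together with an independent set $\{y_1,\dots,y_{n-1}\}$.

Call a row or column \emph{free} if its index is even and it contains no neighbour of any $y_i$.
Among any $L$ consecutive rows at least $n$ are free, and likewise for columns.
Select $n$ free rows among the first $L$ rows of $\Gamma$, and $n$ among the last $L$.
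For each $i$, select one free column among the first $L$ columns of $\Gamma_i$, and one among the last $L$.
Restricted to the rectangle they span, the selected rows and columns induce a subdivision $\Gamma^*$ of the grid on $[2n-2]\times[2n]$, and no $y_i$ has a neighbour in $\Gamma^*$.

Let $F_i$ be the face of $\Gamma^*$ between its columns $2i-1,2i$ and its rows $n,n+1$.
Both $u_i$ and $v_i$ lie strictly inside $F_i$, and no $y_j$ with $j\ne i$ has a neighbour in $F_i$.
Suppose that the columns of $u_i$ and $v_i$ differ by at least $2$, with $u_i$ on the left.
Take the path that runs horizontally from the left side of $F_i$ to $u_i$, through $y_i$ to $v_i$, and horizontally to the right side.
Take also the path from the bottom side to the top side along a column strictly between $u_i$ and $v_i$.
If the columns differ by at most $1$, then the rows differ by at least $2$, and we exchange the roles of rows and columns.
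In both cases we get two disjoint paths joining internal vertices of opposite sides of $F_i$.
Delete all vertices that lie neither in $\Gamma^*$ nor on one of these paths.

In $F_i$, contract the interiors of the left, top, right and bottom sides into the top left, top right, bottom right and bottom left corners, respectively.
Contract the interior of each of the two paths into one of its ends.
The four corners become a clique.
No other edge appears, since the interiors of the two paths have neighbours only on these paths and on the boundary of $F_i$.
Finally, suppress the remaining subdivision vertices, and for each $i\in[n-2]$ contract the edges between columns $2i$ and $2i+1$.
The result is $X_n$.
\end{proof}

\section{Finding a grid with a spine}\label{sec:spine}

\begin{theorem}\label{thm:spine}
For all $k$ and $\Delta$ there is an $N$ such that every graph of maximum degree at most $\Delta$ with a $K_N$ minor contains a $k$-grid with a spine.
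\end{theorem}

We first link a clique model to one side of an induced grid.
The grid given by Theorem~\ref{thm:korhonen} might be cut off from the clique model by a few vertices. We prevent this by passing to a minimal induced subgraph.

\begin{lemma}\label{lem:linked}
For all $n\ge2$ and $\Delta$ there is an $N$ such that every graph $G$ of maximum degree at most $\Delta$ with a $K_N$ minor contains an induced model $W$ of the grid on $[n]^2$ and a model $(C_1,\dots,C_n)$ of $K_n$, disjoint from $W$, such that $C_i$ is adjacent to $W_{(1,i)}$ for every $i$.
\end{lemma}

\begin{proof}
Let $w=w(2n^2)+2n^2$, with the function from Theorem~\ref{thm:linkage}, and let $g=3n^2+w$.
By Theorem~\ref{thm:korhonen} there is an $M$ such that every graph of maximum degree at most $\Delta$ with a $K_M$ minor contains the $(g\times g)$-grid as an induced minor.
Put $N=2M$.

Let $D_1,\dots,D_M,D_1',\dots,D_M'$ be a model of $K_N$.
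Pick $x_i\in D_i$ with a neighbour in $D_i'$, and let $X=\{x_1,\dots,x_M\}$.
Let $G_0$ be a minimal induced subgraph of $G[D_1\cup\dots\cup D_M]$ that has a model of $K_M$ with $x_i$ in its $i$th branch set for all $i$.
We rename this model $(D_1,\dots,D_M)$.

\begin{claim}
If $(A,B)$ is a separation of $G_0$ of order less than $n$ with $X\subseteq A$, then $\tw(G_0[B])<w$.
\end{claim}

Call the components of the graphs $G_0[D_i\cap B]$ \emph{pieces}.
Each $D_i$ is connected and meets $A$, so each piece meets $A\cap B$. Hence there are fewer than $n$ pieces.
Mark all vertices of $A\cap B$, and for every two adjacent pieces mark the ends of one edge between them.
This marks fewer than $n^2$ vertices.
In each piece take a minimal tree containing its marked vertices, and mark also the vertices of degree at least $3$ in this tree.
The set $T$ of marked vertices has size less than $2n^2$, and deleting $T$ from the trees leaves fewer than $2n^2$ disjoint paths.

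If $\tw(G_0[B])\ge w$, we apply Theorem~\ref{thm:linkage} to these paths in $G_0[B\setminus T]$.
We obtain new disjoint trees, each with the same marked vertices as before, that miss a vertex $v\in B\setminus T$.
Replace each piece by its new tree.
The branch sets keep their vertices in $A$, and the choice of the marks ensures that they stay connected and pairwise adjacent.
So $G_0-v$ contradicts the minimality of $G_0$. The claim follows.

\medskip
Take an induced model $W$ of the $(g\times g)$-grid in $G_0$.
Suppose that a separation as in the claim has $W_R\subseteq B$ for a row $R$.
Every column whose branch sets avoid $A\cap B$ meets $R$, so its branch sets lie in $B\setminus A$.
Every row whose branch sets avoid $A\cap B$ meets these columns, so its branch sets lie in $B\setminus A$ too.
There are at least $g-n\ge w$ such rows and as many such columns.
They give a $(w\times w)$-grid minor in $G_0[B]$, contrary to the claim.

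Add to $G_0$ a set $Z$ of $n$ new vertices, each adjacent to all of $X$.
A separation $(A,B)$ of the new graph of order less than $n$ with $Z\subseteq A$ has a vertex of $Z$ in $A\setminus B$, and so $X\subseteq A$.
By the previous paragraph, Theorem~\ref{thm:rooted} applies.
Restrict $W$ to the resulting subgrid, labelled so that $P_i$ ends in $W_{(1,i)}$.
As $|Z|=n$, each $P_i$ has exactly one vertex in $Z$, and its second vertex is some $x_{j(i)}$.
Let $C_i$ be the union of $D'_{j(i)}$ and the interior of $P_i$.
These sets have the required properties.
\end{proof}

We now fold the grid. As for the ladders in \cite{CW}, the connecting paths are put in order by the Erd\H{o}s--Szekeres theorem.

\begin{proof}[Proof of Theorem~\ref{thm:spine}]
Let $r=2k+1$, let $p$ be given by Theorem~\ref{thm:menger} for $q=r^2$, and let $m=4p$.
Apply Lemma~\ref{lem:linked} with $n=rm$, and divide the grid into $r^2$ blocks of size $m\times m$.
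If the trace of $C=C_1\cup\dots\cup C_n$ meets every block, we merge each block into one branch set and take $C$ as the spine.

Otherwise, fix a block that the trace of $C$ misses. It does not meet column $1$.
For each row $i$ through this block, add to $C_i$ all branch sets of row $i$ to the left of the block.
After discarding the rest and relabelling, we have an induced model $W$ of the grid on $[m]^2$ and a model $(C_1,\dots,C_m)$ of $K_m$, disjoint from $W$, such that the trace of $C_i$ is exactly $\{(1,i)\}$.

For $i\in[p]$, let $Q_i$ be a shortest path in $G[C_{2i}\cup C_{2p+2i}]$ from a neighbour of $W_{(1,2i)}$ to a neighbour of $W_{(1,2p+2i)}$.
Only the ends of $Q_i$ have neighbours in the grid model.
Let $A$ and $B$ be the sets of first and last vertices of these paths.
By Theorem~\ref{thm:menger}, the graph $G[Q_1\cup\dots\cup Q_p]$ has $r^2$ pairwise anticomplete $A$--$B$ paths.
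By the Erd\H{o}s--Szekeres theorem we can choose $r$ of them, $R_1,\dots,R_r$, such that $R_j$ has trace $\{(1,s_j),(1,t_j)\}$, where $s_1<\dots<s_r$ are even numbers in $[2p]$ and $t_1,\dots,t_r$ is a strictly monotone sequence in $[2p+2,4p]$.

Partition $[2p]$ into intervals $I_1,\dots,I_r$ with $s_j-1,s_j\in I_j$.
Partition $[2p+2,4p]$ into intervals $J_1,\dots,J_r$ with $t_j\in J_j$.
For $j\in[r]$ and $y\in[k]$, put
\[
W'_{(j,-y)}=W_{\{y+1\}\times I_j},\qquad
W'_{(j,0)}=W_{\{1\}\times I_j}\cup R_j,\qquad
W'_{(j,y)}=W_{\{y\}\times J_j}.
\]
In each of the two partitions, two intervals are consecutive exactly when their indices are.
Row $2p+1$ is unused, so the two halves are joined only through the paths $R_j$.
Hence $W'$ is an induced model of the grid on $[r]\times[-k,k]$.

Let $Z$ be the union of the sets $C_i$ with $i$ odd.
It is connected and disjoint from $W'$, and it is adjacent to each $W'_{(j,0)}$ through $C_{s_j-1}$.
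Shifting the column indices gives a $k$-grid with spine $Z$.
\end{proof}

\section{Finding a jump system}\label{sec:jumps}

\begin{theorem}\label{thm:jumps}
For all $q$, $L$ and $\Delta$ there is a $k$ such that every graph of maximum degree at most $\Delta$ that contains a $k$-grid with a spine contains a $(q,2\Delta+18,L)$-jump system.
\end{theorem}

The bound on the traces does not depend on $q$ or $L$, so this completes the case of bounded degree.

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
By Lemma~\ref{lem:string}, $H$ is an induced minor of some $X_n$.
Let $D=2\Delta+18$, and take $q$ and $L$ from Lemma~\ref{lem:clean}.
Take $k$ from Theorem~\ref{thm:jumps} and $N$ from Theorem~\ref{thm:spine}.
A graph of maximum degree at most $\Delta$ with a $K_N$ minor then contains a $k$-grid with a spine, hence a $(q,D,L)$-jump system, and hence $X_n$ as an induced minor.
\end{proof}

To prove Theorem~\ref{thm:jumps}, we cut the spine into anticomplete paths and stop each as soon as it has made a jump.
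Either many jumps fit into disjoint strips, or many of them land in one distant part of the grid.
In the second case we give up that part and use it to join the jumps in consecutive pairs.
Both the cutting and the joining use the next lemma.

\begin{lemma}\label{lem:pairs}
For every $\Delta$ there is a function $\lambda$ with the following property.
Let $G$ be a connected graph of maximum degree at most $\Delta$, and let $z_1,\dots,z_{\lambda(q)}$ be a sequence of vertices in which no vertex occurs more than $\Delta$ times.
Then there are indices $a_1<b_1<a_2<\dots<a_q<b_q$ and pairwise anticomplete paths $P_1,\dots,P_q$ such that $P_i$ joins $z_{a_i}$ to $z_{b_i}$.
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that the vertices are distinct. Call them \emph{terminals}.
We first show that for every $m$, if the number $n$ of terminals is large enough, then there are two anticomplete connected sets with at least $m$ terminals each.

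We may assume that no proper connected induced subgraph of $G$ contains all terminals.
Choose $b\ge2$ such that every connected graph of maximum degree at most $\Delta$ with more than $b$ vertices has an induced path on $2m+1$ vertices.
Suppose that a block $B$ of $G$ has more than $b$ vertices.
For $v\in V(B)$, let $G_v$ be the component of $G-E(B)$ containing $v$. These components are distinct.
Each contains a terminal, because $G-V(G_v)$ is connected.
Take an induced path on $2m+1$ vertices in $B$.
The unions of the $G_v$ over its first $m$ and over its last $m$ vertices are the desired sets.

If there is no such block, then $\tw(G)<b$.
So there is a set $S$ of at most $b$ vertices such that each component of $G-S$ has at most $n/2$ terminals.
There are at most $b\Delta$ components.
If $n/2>b+b\Delta m$, two of them have at least $m$ terminals.

The lemma now follows by induction on $q$, the case $q=1$ being clear.
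Let $m=\lambda(q-1)\ge2$. Find two anticomplete connected sets and designate $2m$ terminals in each.
Comparing their $m$th terminals, we see that the first $m$ terminals of one set all precede the last $m$ terminals of the other.
Find $P_1$ in the former set, and apply induction in the latter.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jumps}]
Put
\[
n_1=\lambda((4\Delta+1)q),\quad n_2=2n_1(q+2),\quad n_3=\lambda(n_2),\quad k=(2L+2)(n_3+1).
\]
Let $W$ be the model of the grid $\Gamma$ on $[-k,k]^2$, and let $Z$ be the spine.
For $a\in[n_3]$, let $x_a=((2L+2)a,0)$, and choose $z_a\in Z$ with a neighbour in $W_{x_a}$.
No vertex is chosen more than $\Delta$ times.
Lemma~\ref{lem:pairs} gives $n_2$ pairwise anticomplete paths in $G[Z]$, each from some $z_a$ to some $z_b$ with $a<b$.
Let $A$ be the set of their starting indices $a$.

For $a\in A$, let $Y_a$ be the shortest initial segment of the corresponding path whose trace contains a vertex $f_a$ at distance at least $2$ from $x_a$.
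It exists because the trace of the whole path contains $x_b$.
Let $y_a$ be the last vertex of $Y_a$.
The trace of $Y_a-y_a$ lies in the $3\times3$ square around $x_a$.
So the trace of $Y_a$ contains $x_a$ and $f_a$ and has at most $\Delta+9$ vertices.

A \emph{half} of $\Gamma$ is the set of all vertices on one side of a horizontal or vertical line.
A half $U$ \emph{catches} $a\in A$ if $f_a\in U$ and $x_a$ is at distance at least $L+2$ from $U$.

\paragraph{Case 1:} \textsl{Some half $U$ catches $n_1$ indices.}
Let $\Gamma'$ be the subgrid of vertices at distance at least $2$ from $U$.
The set $W_U$ is connected and anticomplete to $W_{\Gamma'}$.
For each caught index $a$, the vertex $x_a$ is $L$-deep in $\Gamma'$, and $y_a$ is the only vertex of $Y_a$ with a neighbour in $W_U$.
Choose such a neighbour $z'_a$.
Lemma~\ref{lem:pairs}, applied in $G[W_U]$, gives $(4\Delta+1)q$ pairwise anticomplete paths $P_i$, where $P_i$ joins $z'_{a_i}$ to $z'_{b_i}$ and $a_1<b_1<a_2<\cdots$.

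The sets $Y'_i=Y_{a_i}\cup P_i\cup Y_{b_i}$ are disjoint and connected.
Draw an arc from $i$ to $j\ne i$ if $y_{a_i}$ or $y_{b_i}$ has a neighbour in $P_j$.
The out-degrees are at most $2\Delta$, and every edge between two of the sets gives an arc.
By Observation~\ref{obs:digraph}, $q$ of the sets are pairwise anticomplete.
The trace of $Y'_i$ in $\Gamma'$ has at most $2\Delta+18$ vertices and contains $x_{a_i}$ and $x_{b_i}$.
Both are $L$-deep in the strip of $\Gamma'$ with columns $[(2L+2)a_i-L,\,(2L+2)b_i+L]$.
These strips are disjoint, so we have a jump system on $\Gamma'$.

\paragraph{Case 2:} \textsl{Every half catches fewer than $n_1$ indices.}
If $f_a$ is not $L$-deep in $\Gamma$, then $a$ is caught by one of the four halves formed by the first or last $L$ rows or columns.
Discard these indices. At least $2n_1q$ remain.
For each remaining $a$, let $\Gamma_a$ be the smallest strip in which $x_a$ and $f_a$ are $L$-deep.

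Suppose that $\Gamma_a$ contains column $c$.
If the column of $x_a$ is at most $c-2L-2$, then the half $\{(x,y):x\ge c-L\}$ catches $a$.
If it is at least $c+2L+2$, then the half $\{(x,y):x\le c+L\}$ catches $a$.
At most two indices satisfy neither condition.
Thus every column lies in at most $2n_1$ of the strips.
As the strips correspond to intervals, they can be partitioned into $2n_1$ families of disjoint strips.
One family has at least $q$ members, and with the corresponding sets $Y_a$ it forms a jump system.
\end{proof}

\section{Finding a star partition}\label{sec:star}

We now pass from bounded degree to $K_{1,d}$-free graphs.
The \emph{load} of a partition of $V(G)$ is the largest number of parts met by the closed neighbourhood $N[v]$ of a single vertex.
In the next theorem $H$ is arbitrary.

\begin{theorem}\label{thm:load}
For every graph $H$ and every $d\ge2$ there is a $c$ such that every $K_{1,d}$-free graph excluding $H$ as an induced minor has a star partition of load at most $c$.
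\end{theorem}

The quotient may still have large degree, but its subcubic minors lift to induced subgraphs of bounded degree.

\begin{lemma}\label{lem:lift}
Let $\PP$ be a star partition of $G$ of load at most $c$, and let $F$ be a minor of $G/\PP$ of maximum degree at most $3$.
Then $F$ is a minor of an induced subgraph of $G$ of maximum degree less than $4c$.
\end{lemma}

\begin{proof}
As $F$ is subcubic, $G/\PP$ has a subgraph $F'$ that is a subdivision of $F$.
For each edge of $F'$ choose an edge of $G$ between the corresponding parts.
Let $U$ consist of the ends of these edges and the centres of the parts in $V(F')$.
Each such part meets $U$ in a connected set of at most four vertices.
So $G[U]$ has $F'$ as a minor, and each closed neighbourhood contains at most $4c$ vertices of $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c$ from Theorem~\ref{thm:load}, and $N$ from Theorem~\ref{thm:degree} with $\Delta=4c$.
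Fix a subcubic graph $F$ with a $K_N$ minor, and let $t=|V(F)|$.
Suppose that $G$ excludes $H$ as an induced minor, and let $\PP$ be a star partition of load at most $c$.
If $G/\PP$ had a $K_t$ minor, it would have an $F$ minor.
By Lemma~\ref{lem:lift} and Theorem~\ref{thm:degree}, $G$ would then contain $H$ as an induced minor.
\end{proof}

The proof of Theorem~\ref{thm:load} adapts the cop decomposition of graphs excluding a minor \cite{Andreae,AGGNT}, which repeatedly removes a union of shortest paths touching all adjacent earlier pieces.
In the induced setting, the vertices at which the pieces touch may form a large clique.
To rule this out, each new piece absorbs all neighbours of these vertices in the current component.

\begin{proof}[Proof of Theorem~\ref{thm:load}]
We partition $V(G)$ into sets $B_1,B_2,\dots$.
Suppose that $B_1,\dots,B_{j-1}$ have been chosen and do not cover $V(G)$.
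Let $C_j$ be the vertex set of a component of $G-(B_1\cup\dots\cup B_{j-1})$, and let $I_j$ be the set of $i<j$ such that $B_i$ is adjacent to $C_j$.
For each $i\in I_j$, choose $u_{ij}\in B_i$ with a neighbour in $C_j$, and a maximal independent subset $T_{ij}$ of $N(u_{ij})\cap C_j$.
Then $1\le|T_{ij}|<d$.
Pick $r_j\in C_j$. Let $S_j$ consist of $r_j$ and one shortest path of $G[C_j]$ from $r_j$ to each vertex of $\bigcup_{i\in I_j}T_{ij}$.
Put $B_j=N[S_j]\cap C_j$.

For $i<j$, the set $C_j$ is either contained in $C_i\setminus B_i$ or anticomplete to $C_i$. The former holds if $i\in I_j$.
This gives the following properties.
\begin{enumerate}
\item[(a)] The sets $S_j$ are connected, and $S_i$ is anticomplete to $C_j$, hence to $S_j$, for all $i<j$.
\item[(b)] For $i\in I_j$, the vertex $u_{ij}$ lies in $B_i\setminus S_i$ and has neighbours in both $S_i$ and $S_j$. Also $N(u_{ij})\cap C_j\subseteq B_j$, by the maximality of $T_{ij}$.
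\item[(c)] If $i<j$ both lie in $I_l$, then $i\in I_j$, because $C_l\subseteq C_j$.
\end{enumerate}

\begin{claim}
There is a $k$, depending only on $H$ and $d$, such that $|I_l|<k$ for all $l$.
\end{claim}

By (c), $u_{ij}$ is defined for all $i<j$ in $I_l$. We also write it as $u_{ji}$.
If $i<j<a$ lie in $I_l$, then $B_a\subseteq C_j\setminus B_j$, so by (b)
\begin{equation}\label{eq:later}
u_{ij}\text{ has no neighbour in }B_a.
\end{equation}
In particular, the vertices $u_{ij}$ are distinct.

Let $m=\max\{2d+2,\,|V(H)|+|E(H)|\}$, and suppose that $I_l$ is very large.
By Ramsey's theorem it has a subset of size $m$, which we identify with $[m]$ preserving the order, with two properties.
For distinct $i,j,a$, whether $u_{ij}$ has a neighbour in $S_a$ depends only on their relative order.
For distinct $i,j,a,b$, whether $u_{ij}$ is adjacent to $u_{ab}$ depends only on their relative order.

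If some $u_{ij}$ had a neighbour in $S_a$ with $a\notin\{i,j\}$, we could choose $i$ and $j$ so that this holds for $d$ values of $a$.
By (a), this would give an induced $K_{1,d}$.
Next we show that $u_{ij}$ and $u_{ab}$ are non-adjacent when the four indices are distinct.
\begin{itemize}
\item For $i<j<a<b$, this follows from \eqref{eq:later}.
\item If they were adjacent for $i<a<b<j$, then $u_{1,m}$ would be adjacent to $u_{2s,2s+1}$ for all $s\in[d]$. These $d$ vertices are independent by the first case.
\item If they were adjacent for $i<a<j<b$, then $u_{1,d+2}$ would be adjacent to $u_{d+2-s,\,d+2+s}$ for all $s\in[d]$. These $d$ vertices are independent by the second case.
\end{itemize}
Now identify the vertices and edges of $H$ with distinct elements of $[m]$.
For $v\in V(H)$, let $W_v$ consist of $S_v$ and the vertices $u_{ve}$ for all edges $e$ at $v$.
For each edge $e$, add $S_e$ to the set of one of its ends.
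These sets form a model of $H$.
The sets of two non-adjacent vertices involve disjoint sets of indices, so they are anticomplete.
Thus the model is induced, and this contradiction proves the claim.

\medskip
Assign each vertex of $B_j\setminus S_j$ to one of its neighbours in $S_j$.
This gives a star partition $\PP$ whose centres are the vertices of the sets $S_j$.
It remains to bound its load.

By the claim, the sets $B_j$ can be greedily coloured with $k$ colours so that sets of the same colour are anticomplete.
Fix a vertex $v$. Since $\alpha(N[v])<d$, the set $N[v]$ meets fewer than $kd$ of the sets $B_j$.
Fix one of them, and let $T$ be a maximal independent subset of $N[v]\cap B_j$, so that $|T|<d$.
The centre of any part meeting $N[v]\cap B_j$ is joined to $T$ by a path of length at most $2$ in $G[C_j]$.
The set $S_j$ is a union of at most $kd$ shortest paths of $G[C_j]$, and each has at most five vertices within two steps of a given vertex of $T$.
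So $N[v]\cap B_j$ meets at most $5kd^2$ parts, and the load is at most $5k^2d^3$.
\end{proof}

\section{Consequences and tightness}\label{sec:cons}

If $\PP$ is a star partition of a $K_{1,d}$-free graph $G$ with $d\geq 2$, then replacing each part by its vertices in a tree-decomposition of $G/\PP$ shows that
\begin{equation}\label{eq:tw}
\atw(G)\le(d-1)\bigl(\tw(G/\PP)+1\bigr).
\end{equation}

\subsection{Excluding a planar graph}

This case needs only Theorem~\ref{thm:load} and Lemma~\ref{lem:lift}.
As in \cite{HJ}, the last step is to apply Korhonen's theorem to an induced subgraph of bounded degree.

\begin{corollary}
Conjecture~\ref{conj:grid} holds.
\end{corollary}

\begin{proof}
Let $G$ be $K_{1,d}$-free and exclude the $(k\times k)$-grid as an induced minor, and let $\PP$ be a star partition of bounded load.
By Lemma~\ref{lem:lift} and Theorem~\ref{thm:korhonen}, the subcubic minors of $G/\PP$ have bounded treewidth.
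So $G/\PP$ has no large wall as a minor, and its treewidth is bounded by the Grid Theorem.
Now apply \eqref{eq:tw}.
\end{proof}

\subsection{Excluding a string graph}

Theorem~\ref{thm:main} transfers results on minor-closed classes to our setting. We give two examples.

\begin{corollary}
Let $H$ be a string graph, and let $G$ be a $K_{1,d}$-free graph excluding $H$ as an induced minor.
\begin{enumerate}
\item We have $\atw(G)\le a\sqrt{\alpha(G)}$, where $a$ depends only on $H$ and $d$.
\item For every $p$, the set $V(G)$ can be partitioned into $p+1$ sets, any $p$ of which induce a graph of tree-independence number bounded in terms of $H$, $d$ and $p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\PP$ be the partition in the proof of Theorem~\ref{thm:main}.
Its centres induce a graph of maximum degree less than $c$, so $|\PP|\le c\,\alpha(G)$.
A $K_t$-minor-free graph on $m$ vertices has treewidth $\mathcal O_t(\sqrt m)$ \cite{AST}.
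It also has a vertex partition into $p+1$ sets, any $p$ of which induce a graph of treewidth bounded in terms of $t$ and $p$ \cite{DeVos}.
Both statements now follow from \eqref{eq:tw}.
\end{proof}

Large cliques are one reason for a large Hadwiger number. In $K_{1,d}$-free graphs, crossed grids are the only other one.

\begin{corollary}
For a hereditary class $\mathcal G$ of $K_{1,d}$-free graphs, the following are equivalent.
\begin{enumerate}
\item $\mathcal G$ excludes some $K_{s,s}$ as an induced minor.
\item $\mathcal G$ excludes some string graph, equivalently some $X_n$, as an induced minor.
\item On $\mathcal G$, the Hadwiger number is bounded by a function of the clique number.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement implies the second because $K_{s,s}$ is a string graph.
By Ramsey's theorem, the maximum degree of a $K_{1,d}$-free graph is bounded in terms of $d$ and its clique number.
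So the second statement implies the third by Theorem~\ref{thm:degree}.

Suppose that the first statement fails. Let $F$ be any subcubic bipartite graph, and take $G\in\mathcal G$ with an induced model of some $K_{s,s}$ containing $F$.
Choose an edge of $G$ for each edge of $F$.
In each branch set, connect the at most three chosen ends by at most two induced paths.
These paths induce a graph in $\mathcal G$ with an $F$ minor.
Its clique number is at most $8$, since a clique meets at most two branch sets.
As $F$ can have arbitrarily large Hadwiger number, the third statement fails.
\end{proof}

\subsection{Excluding any other graph}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Let $c=5t$.
We construct a string graph $G$ of maximum degree at most $4$ such that $G/\PP$ has a $K_t$ minor whenever the parts of $\PP$ are connected and have at most $c$ vertices.
This suffices: such a graph is $K_{1,5}$-free, it excludes $H$ as an induced minor, and its sets of independence number at most $t$ have at most $c$ vertices.

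Draw a subcubic graph $F$ with a $K_t$ minor in the plane, with finitely many crossings, each of two edges.
Replace a small disc around each crossing by the following gadget.
Take a cylindrical grid with four concentric cycles and $2c+4$ radial paths.
Attach the four edge ends entering the disc, in their cyclic order, to four distinct vertices of the outer cycle, the \emph{terminals}.
Let $p_0,\dots,p_{2c+3}$ be the inner cycle.
Inside it draw a \emph{central path} $v_0v_1\cdots v_c$, and join each $v_i$ to $p_{2i}$ and $p_{2i+3}$.
This can be done so that the only crossings are between $v_ip_{2i+3}$ and $v_{i+1}p_{2i+2}$ for $0\le i<c$.

Call the vertices constructed so far \emph{original}.
Obtain $G$ by subdividing $c$ times every edge not on a central path, placing the new vertices of a crossed edge between the crossing and the inner cycle.
Split each edge of the drawing at an interior point, and represent each vertex by the union of the closed pieces at it.
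We choose the splitting points so that each crossing lies in the pieces at $v_i$ and $v_{i+1}$.
As these two vertices are adjacent, $G$ is a string graph.

Let $\PP$ be a partition as above.
In each gadget some $v_i$ and $v_{i+1}$ lie in different parts.
By Menger's theorem, the cylindrical grid has four disjoint paths from $p_{2i},p_{2i+2},p_{2i+3},p_{2i+5}$ to the terminals.
Indeed, any three vertices miss one of the cycles, a radial path at one of these four vertices, and a radial path at a terminal.
By planarity the four paths preserve the cyclic order.
Together with the subdivided edges at $v_i$ and $v_{i+1}$, they therefore join opposite terminals by two disjoint paths.

Doing this in every gadget gives a subdivision $F'$ of $F$ in $G$ that uses no edge of a central path, and only the vertices $v_i,v_{i+1}$ of each.
Two original vertices in one part must lie on the same central path, so no part contains two original vertices of $F'$.
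A part that meets $F'$ thus either lies inside one subdivided edge, or meets $F'$ in one original vertex and initial segments of the subdivided edges at it.
Hence contracting the parts turns $F'$ into another subdivision of $F$, and $G/\PP$ has a $K_t$ minor.
\end{proof}

\section{Conclusion}\label{sec:conc}

Theorems~\ref{thm:main} and~\ref{thm:tight} determine the excluded graphs for which contracting connected sets of bounded independence number reduces induced minors in $K_{1,d}$-free graphs to ordinary minors.
They give no structure theorem when $H$ is not a string graph, although Theorem~\ref{thm:load} remains available.
The proof of Theorem~\ref{thm:tight} relies on the parts being connected, which suggests dropping that requirement.

\begin{conjecture}
For every graph $H$ and every $d$ there is a $t$ such that every $K_{1,d}$-free graph excluding $H$ as an induced minor has a partition into sets of independence number at most $t$, not necessarily connected, whose quotient has no $K_t$ minor.
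\end{conjecture}

A second direction is to allow large induced stars.
Theorem~\ref{thm:load} then fails already for trees of large degree, so a different way of choosing the quotient would be needed.

\begin{conjecture}
For every string graph $H$ there is a $t$ such that the graphs excluding $H$ as an induced minor are uniformly quasi-isometric to graphs with no $K_t$ minor.
\end{conjecture}

Finally, our bounds pass through Korhonen's theorem and the Unique Linkage Theorem, and we have not tried to optimize them.
We do not know whether a clique minor of order polynomial in $n$ and $\Delta$ forces $X_n$ as an induced minor.

\end{document}
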